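\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal A}
\newcommand{\1}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ro}{\Re_\omega}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extremes of characteristic polynomials]{Tightness of the maximum of the characteristic polynomial and optimal bulk rigidity for Wigner matrices and Gaussian $\beta$-ensembles}
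\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real symmetric and complex Hermitian Wigner matrices with subgaussian entries, and the Gaussian $\beta$-ensemble for every $\beta>0$. We prove that the maximum of the centered log-characteristic polynomial over an interval in the bulk equals $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ up to a tight error. This gives the bulk form of the Fyodorov--Simm prediction at the level of tightness and shows that it is universal. The same expansion holds for $\pi$ times the extremes of the centered eigenvalue counting function, which determines the largest displacement of a bulk eigenvalue to within a tight number of spacings. The proof builds a concentric decomposition of the field by revealing the matrix one row at a time, and compares the resulting backbone with a Gaussian random walk below a barrier.
\end{abstract}

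\maketitle

\section{Introduction}

The logarithm of the characteristic polynomial of a large random matrix is a basic non-Gaussian example of a log-correlated field, and much work has gone into its extreme values. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of a Hermitian random matrix whose empirical spectral law tends to the semicircle density $\rho(x):=\frac1{2\pi}\sqrt{(4-x^2)_+}$. The field in question is
\begin{equation}
\LL_N(z):=\sum_{i=1}^N\log(z-\lambda_i)-N\int\log(z-y)\rho(y)\,dy,\qquad \im z\ge0,
\end{equation}
with arguments taken in $[0,\pi]$ and $\arg0:=0$. On the real line, $\re\LL_N$ is the centered log-modulus of the characteristic polynomial, while
\begin{equation}\label{counting}
\im\LL_N(x)=\pi\Bigl(N\int_{-\infty}^x\rho-\#\{i:\lambda_i\le x\}\Bigr).
\end{equation}
In the bulk both parts have variance about $\beta^{-1}\log N$, where $\beta$ is the Dyson index. The analogy with branching Brownian motion \cite{Bramson} suggests that each of them peaks at height
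\begin{equation}
m_N:=\sqrt{\frac2\beta}\Bigl(\log N-\frac34\log\log N\Bigr)
\end{equation}
with fluctuations of order one. Predictions of this kind were made by Fyodorov, Hiary and Keating \cite{FHK} for random unitary matrices and the Riemann zeta function, and by Fyodorov and Simm \cite{FS} for the Gaussian Unitary Ensemble (GUE).

On the unit circle the picture is now well understood. Arguin, Belius and Bourgade \cite{ABB} found the leading term and Paquette and Zeitouni \cite{PZ1} the second. Chhaibi, Madaule and Najnudel \cite{CMN} proved tightness for the circular $\beta$-ensemble, and convergence in law followed in \cite{PZ2}. The last two works rely on the independence of the Verblunsky coefficients.

Less is known on the real line. Lambert and Paquette \cite{LP} obtained the leading order of the maximum for the GUE. Claeys, Fahs, Lambert and Webb \cite{CFLW} did so for the counting function of unitarily invariant ensembles. The closest earlier work is that of Bourgade, Lopatto and Zeitouni \cite{BLZ}. They proved that the maxima of both parts are $(1+o(1))m_N$ for Wigner matrices and for $\beta$-ensembles. They also showed that, for Wigner matrices with a Gaussian component, the maximum agrees with that of the corresponding Gaussian ensemble up to a tight error. As far as we know, neither tightness around $m_N$ nor the $\log\log N$ term has been established for any of these models, the GUE included.

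In this paper we prove both, in the bulk, for all subgaussian Wigner matrices and all Gaussian $\beta$-ensembles. The entries need no density, so random sign matrices are covered. Our guide is the concentric decomposition that Biskup and Louidor \cite{BL} introduced for the two-dimensional discrete Gaussian Free Field. It turns out that the growing corners of a Wigner matrix supply a decomposition of the same kind.

\section{Main results}

We state the results first. Section~\ref{sec-outline} describes the proof and the origin of its ingredients.

\subsection{Maximum of the characteristic polynomial}
We treat two models.
\begin{enumerate}
\item[(W)] $\beta\in\{1,2\}$ and $\lambda_i$ are the eigenvalues of $H=N^{-1/2}W$, where $W$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). The entries $\{W_{ij}:i\le j\}$ are independent and centered, and $\E|W_{ij}|^2=1$ for $i<j$. If $\beta=2$, the real and imaginary parts of each off-diagonal entry are independent with variance $1/2$. Finally, $\E\exp(c_0|W_{ij}|^2)\le2$ for a fixed $c_0>0$ and all $i,j$.
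\item[(G)] $\beta>0$ and the $\lambda_i$ have joint density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\frac{\beta N}4\sum_i\lambda_i^2}$.
\end{enumerate}
Fix $\omega\in\{1,\mathrm i,-\mathrm i\}$ and write $\Ro a:=\re(\omega a)$, which is one of $\re a$, $-\im a$ and $\im a$. Fix also a compact interval $I\subset(-2,2)$ of positive length, and put
\[
\MM_N:=\sup_{x\in I}\Ro\LL_N(x).
\]

\begin{theorem}[Tightness]\label{thm-main}
In models {\rm(W)} and {\rm(G)}, for each choice of $\omega$ and $I$,
\[
\lim_{y\to\infty}\limsup_{N\to\infty}\P\bigl(|\MM_N-m_N|>y\bigr)=0.
\]
\end{theorem}

For the upper tail we obtain a bound of the form familiar from branching random walks.

\begin{theorem}[Upper tail]\label{thm-tail}
There is $C<\infty$ such that, for all large $N$ and all $1\le y\le\sqrt{\log N}$,
\[
\P\bigl(\MM_N>m_N+y\bigr)\le Cy\,e^{-\sqrt{2\beta}\,y}.
\]
\end{theorem}

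\subsection{Eigenvalue rigidity}
Define the classical locations $\gamma_i$ by $\int_{-\infty}^{\gamma_i}\rho=i/N$. The choices $\omega=\pm\mathrm i$ give the following.

\begin{corollary}[Optimal bulk rigidity]\label{cor-rigidity}
In models {\rm(W)} and {\rm(G)}, for each $\alpha\in(0,\frac12)$ and each choice of sign, the random variables
\[
\max_{\alpha N\le i\le(1-\alpha)N}\ \pm\,\pi N\rho(\gamma_i)(\lambda_i-\gamma_i)\ -\ m_N
\]
are tight as $N\to\infty$.
\end{corollary}

\subsection{Heuristics and outline}\label{sec-outline}
Biskup and Louidor \cite{BL} split the free field near a point into contributions from concentric dyadic scales. The values of these contributions at the center form a backbone random walk. A control variable records the largest scale at which the walk stops describing the field, and the small probability of such a failure \emph{multiplies} the probability that the walk obeys a barrier. This product structure is what allows one to work down to the microscopic scale with no loss.

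We follow this plan without Gaussianity or independence between scales. Let $H_n$ be the top-left $n\times n$ corner of $H$. We evaluate its centered log-characteristic polynomial at the moving point $z_n=\sigma+n/(N\sigma)$, where $\sigma$ lies near the unit circle. When $j$ rows remain, $z_n$ is at distance of order $j/N$ from the real axis. The motion of $z_n$ cancels the first-order effect of the fluctuations of the Stieltjes transform. What remains of each increment is essentially a centered quadratic form in the new row, contributing variance $1/(\beta j)$. Grouping the rows by the dyadic size of $j$ gives the concentric decomposition and its backbone.

The usual local laws cannot serve as control variables at the last scales. They lose a factor $N^\eps$, and they are not conditional on the earlier scales. Instead we show that the Stieltjes transform and its derivative at $z_n$ obey a closed, stable recursion with subgaussian noise (Lemma~\ref{lem-stability}). We then compare the backbone with a Gaussian walk up to a \emph{multiplicative} error (Proposition~\ref{prop-compare}), so the comparison applies to barrier events of very small probability.

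Section~\ref{sec3} sets up the decomposition, Section~\ref{sec4} reduces it to a random walk, and Section~\ref{sec5} proves the theorems. The published results that we use are stated in the Appendix.

Several other ingredients are borrowed. Revealing a Wigner matrix row by row is a classical route to central limit theorems; see \cite{BY}. Following a resolvent along characteristics is standard for Dyson Brownian motion \cite{HL,vSW}, and Cipolloni and Landon \cite{CL} used it to expose a branching structure for i.i.d.\ matrices. The comparison step is a version of Lindeberg's replacement method. The barrier and moment computations of Section~\ref{sec5} follow the pattern of \cite{Bramson,AS,BDZ}.

\subsection{Connections and open questions}
The conjecture in \cite{FS} goes beyond Theorem~\ref{thm-main} in two ways: it concerns the whole spectrum, and it predicts a limit law. We prove neither of these. Our estimates degenerate near $\pm2$, and a limit law would require information on the last few rows, for which we only have bounds.

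\begin{question}
Does $\MM_N-m_N$ converge in law to a randomly shifted Gumbel variable? Does Theorem~\ref{thm-main} hold for $I=[-2,2]$?
\end{question}

The leading-order results of \cite{BLZ} allow heavier tails and general potentials, and it would be interesting to reach tightness in that generality.

\section{Field along a characteristic}\label{sec3}

Constants $C,c$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $\beta$, $c_0$ and $I$. Unless we say otherwise they do not depend on $N$ or on the large integer $K$ introduced below. We always take $K$ sufficiently large and then $N$ sufficiently large depending on $K$.

\subsection{Adding one row}
In model (W), let $H_n$ be the top-left $n\times n$ corner of $H$, so that
\begin{equation}\label{border}
H_{n+1}=\begin{pmatrix}H_n&v_n\\ v_n^*&d_n\end{pmatrix}.
\end{equation}
In model (G), let $H_0$ be empty and let $H_{n+1}$ be the diagonal matrix with the same spectrum as the right-hand side of \eqref{border}. Here $d_n$ is $\mathcal N(0,\frac2{\beta N})$ and $v_n(i)=\sqrt{\chi_{n,i}/N}$, where the $\chi_{n,i}$ are Gamma variables with mean $1$ and variance $2/\beta$, all independent. By Lemma~\ref{A-corners}, the spectrum of $H_N$ has law (G).

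In both models $(v_n,d_n)$ is independent of $\FF_n:=\sigma(H_0,\dots,H_n)$. We write $\E_n$ and $\P_n$ for conditioning on $\FF_n$. Set
\[
R_n(z):=(z-H_n)^{-1},\qquad g_n(z):=\tfrac1N\Tr R_n(z),\qquad L_n(z):=\Tr\log(z-H_n),
\]
\[
\xi_n(z):=d_n+v_n^*R_n(z)v_n-g_n(z),\qquad Q_n(z):=z-g_n(z)-\xi_n(z).
\]
Then $L_n'=Ng_n$ and $\E_n\xi_n(z)=0$.

\begin{lemma}\label{lem-det}
For $\eta:=\im z>0$ we have $\im Q_n(z)>0$ and $L_{n+1}(z)-L_n(z)=\log Q_n(z)$. Moreover, for $r=0,1,2,3$,
\begin{equation}\label{det-bounds}
|g_n^{(r)}(z)|\le r!\,|g_n(z)|\,\eta^{-r},\qquad|g_{n+1}^{(r)}(z)-g_n^{(r)}(z)|\le CN^{-1}\eta^{-r-1}.
\end{equation}
\end{lemma}

\begin{proof}
Schur's formula gives $\det(z-H_{n+1})=Q_n(z)\det(z-H_n)$. Also
\[
\im Q_n=\eta\,(1+v_n^*R_nR_n^*v_n)\ge\eta\,|Q_n'|.
\]
The branches of the logarithms match as $z\to\mathrm i\infty$, which proves the identity. Hence $|g_{n+1}-g_n|=|Q_n'|/(N|Q_n|)\le1/(N\eta)$, and Cauchy's estimate handles the derivatives. The first bound in \eqref{det-bounds} follows from $\Tr R_nR_n^*=N|\im g_n|/\eta$.
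\end{proof}

We will also use an elementary inequality. For any determination of the logarithm with imaginary part in $[-\pi,\pi]$,
\begin{equation}\label{log-ineq}
\Ro\log(1+a)\le\Ro a+C\min\{|a|,|a|^2\},\qquad a\in\mathbb C.
\end{equation}
This is Taylor's formula if $|a|\le\frac12$. Otherwise the left-hand side is at most $\max\{\pi,|a|\}$.

Put $e_n(z):=N^{-2}\sum_i|R_n(z)_{ii}|^2$ in model (W) and $e_n(z):=0$ in model (G).

\begin{lemma}\label{lem-noise}
If $1\le\ell\le2N$, $\im z\asymp\ell/N$ and $|g_n(z)|\le C$, then
\begin{equation}\label{noise-tail}
\P_n\Bigl(\,\sum_{r=0}^2(\ell/N)^r|\xi_n^{(r)}(z)|>x\Bigr)\le Ce^{-c\ell\min\{x,x^2\}},\qquad x>0.
\end{equation}
For all non-real $z,z'$,
\begin{equation}\label{noise-cov}
\E_n\bigl[\xi_n(z)\xi_n(z')\bigr]=\frac2{\beta N}\,\frac{g_n(z')-g_n(z)}{z-z'}+O\bigl(N^{-1}+e_n(z)+e_n(z')\bigr),
\end{equation}
where the quotient means $-g_n'(z)$ if $z=z'$.
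\end{lemma}

\begin{proof}
The matrices $(\ell/N)^rR_n^{r+1}$, $r\le2$, have operator norm $O(N/\ell)$ and squared Hilbert--Schmidt norm $O(N^2/\ell)$. So \eqref{noise-tail} follows from Lemma~\ref{A-HW} and $\P(|d_n|>x)\le2e^{-cNx^2}$.

In model (W), expand the two quadratic forms. The off-diagonal terms give $\frac2\beta N^{-2}\sum_{i\ne j}R_n(z)_{ij}R_n(z')_{ji}$. Here we use that $R_n$ is symmetric if $\beta=1$ and that $\E W_{ij}^2=0$ if $\beta=2$. The diagonal terms are $O(e_n(z)+e_n(z'))$, and $\E d_n^2=O(1/N)$. In model (G) the expansion gives exactly $\frac2\beta N^{-2}\Tr R_n(z)R_n(z')+\E d_n^2$. The resolvent identity yields \eqref{noise-cov} in both cases.
\end{proof}

\subsection{Concentric decomposition}
For $t>0$ let $\Lambda(t,z):=t\int\log(z-\sqrt t\,y)\rho(y)\,dy$, and let $\Lambda(0,z):=0$. If $z=\sigma+t/\sigma$ with $\im\sigma>0$ and $|\sigma|^2>t$, the Joukowski parametrization of the semicircle law gives
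\begin{equation}\label{Lambda}
\Lambda=t\log\sigma+\frac{t^2}{2\sigma^2},\qquad\partial_z\Lambda=\frac t\sigma,\qquad\partial_z^2\Lambda=\frac{t}{t-\sigma^2},\qquad\partial_t\Lambda=\log\sigma.
\end{equation}
Define
\[
z_n:=\sigma+\frac n{N\sigma},\qquad j_n:=N|\sigma|^2-n,\qquad X_n(\sigma):=L_n(z_n)-N\Lambda(n/N,z_n).
\]
Then $\im z_n=j_n\im\sigma/(N|\sigma|^2)$, $X_0=0$ and $X_N(\sigma)=\LL_N(z_N)$. The function $X_n$ is analytic wherever $\im\sigma>0$ and $j_n>0$.

Choose $\vartheta\in(0,\pi/2)$ with $I\subset(-2\cos\vartheta,2\cos\vartheta)$ and set
\[
\Gamma:=\bigl\{\sigma:|\sigma|^2=1+K/N,\ \vartheta\le\arg\sigma\le\pi-\vartheta\bigr\}.
\]
Let $M$ be the largest integer with $K2^M\le N+K$. For $0\le k\le M$ put
\[
\ell_k:=K2^{M-k},\qquad\Omega_k:=\bigl\{\sigma:\dist(\sigma,\Gamma)\le\tfrac{\sin\vartheta}{20}\,\ell_k/N\bigr\}.
\]
Let $n_0:=0$ and $n_k:=N+K-\ell_k$ for $k\ge1$. Thus $\ell_k\asymp N2^{-k}$ and $n_M=N$.

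\emph{Stage $k$} consists of the steps $n\to n+1$ with $n_{k-1}\le n<n_k$. It has $\ell_k$ steps if $k\ge2$, and at most $3\ell_1$ steps if $k=1$. We call it \emph{early} if $\ell_k>\sqrt N$ and \emph{late} otherwise. The concentric decomposition is the telescoping sum $X_{n_k}=\sum_{i\le k}(X_{n_i}-X_{n_{i-1}})$, whose $i$-th term is analytic in a disc of radius of order $2^{-i}$ about each point of $\Gamma$. We write
\[
Y_k=Y_k(\sigma):=\Ro X_{n_k}(\sigma).
\]

Whenever we discuss stage $k$ we assume $\sigma\in\Omega_{k-1}$ and abbreviate $\ell:=\ell_k$. Then $0.9\le|\sigma|\le1.2$, $\im\sigma\ge c$ and $|j_n-(N+K-n)|\le\ell/4$. Consequently
\[
j_n\asymp\ell\quad\text{and}\quad\im z_n\asymp\ell/N,\qquad n_{k-1}\le n\le n_k.
\]
The quantities that need to be controlled are
\[
\delta_n:=g_n(z_n)-\frac n{N\sigma},\qquad u_n:=\frac{g_n'(z_n)}N,\qquad\Xi_n:=\sum_{r=0}^2(\ell/N)^r|\xi_n^{(r)}(z_n)|.
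\]
From now on $\xi_n$ without an argument means $\xi_n(z_n)$. Note that $Q_n(z_n)=\sigma-\delta_n-\xi_n$.

\subsection{Useful estimates}
By \eqref{det-bounds}, $|g_n(z)|$ changes by a bounded factor when $z$ moves by $O(\ell/N)$ at height of order $\ell/N$. It changes by $O(1)$ when $O(\ell)$ rows are added. Hence there is a constant $C_1\ge2$ such that
\begin{equation}\label{apriori}
|\delta_{n_{k-1}}|\le\tfrac14\quad\Longrightarrow\quad|g_n(z_n)|\le C_1\ \text{ for all }n_{k-1}\le n\le n_k.
\end{equation}

\begin{lemma}\label{lem-step}
Let $n$ be a step of stage $k$ with $|g_n(z_n)|\le C_1$. Put $a_n:=(g_{n+1}-g_n)(z_n)$ and $a_n':=N^{-1}(g_{n+1}'-g_n')(z_n)$. Then $\ell|u_n|+\ell|a_n|+\ell^2|a_n'|\le C$ and
\begin{align}
X_{n+1}-X_n&=\log\Bigl(1-\frac{\delta_n+\xi_n}\sigma\Bigr)+\frac{\delta_n+a_n}\sigma+O\bigl(|u_n|+N^{-1}+\ell^{-2}\bigr),\label{step-X}\\
\delta_{n+1}-\delta_n&=a_n+\frac{u_n-N^{-1}}\sigma+O(\ell^{-2}),\label{step-delta}\\
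u_{n+1}-u_n&=a_n'+\frac{g_n''(z_n)}{N^2\sigma}+O(\ell^{-3}).\label{step-u}
\end{align}
Suppose in addition that $|\delta_n|\le\frac14$, and let
\[
\bar a_n:=\frac{N^{-1}-u_n}{\sigma-\delta_n},\qquad\bar a_n':=-\frac{g_n''(z_n)}{N^2(\sigma-\delta_n)}-\bar a_n^2.
\]
Then
\begin{gather}
\ell|a_n-\bar a_n|+\ell^2|a_n'-\bar a_n'|\le C\min\{\Xi_n,1\},\label{a-size}\\
\ell\,|\E_na_n-\bar a_n|+\ell^2\,|\E_na_n'-\bar a_n'|\le C/\ell.\label{a-mean}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is \eqref{det-bounds}. For the three expansions, first add the row at the fixed point $z_n$ and then move to $z_{n+1}=z_n+1/(N\sigma)$. Along the move, $g_{n+1}^{(r)}=O((N/\ell)^r)$. Taylor's formula gives
\[
L_{n+1}(z_{n+1})-L_{n+1}(z_n)=\frac{g_n(z_n)+a_n}\sigma+O(|u_n|+\ell^{-2}).
\]
By \eqref{Lambda}, the centering increases by $\log\sigma+n/(N\sigma^2)+O(1/N)$. Together with Lemma~\ref{lem-det}, this proves \eqref{step-X}. The logarithm there has imaginary part in $(-\pi,\pi)$, because $Q_n$ and $\sigma$ both lie in the upper half-plane. First-order expansions of $g_{n+1}$ and $g_{n+1}'$, with \eqref{det-bounds}, give \eqref{step-delta} and \eqref{step-u}.

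Next, $a_n=Q_n'/(NQ_n)$ and $a_n'=Q_n''/(N^2Q_n)-a_n^2$, evaluated at $z_n$. Regard $\ell a_n$ and $\ell^2a_n'$ as functions of the centered vector $((\ell/N)^r\xi_n^{(r)})_{r\le2}$. On $\{\Xi_n\le\frac14\}$ we have $|Q_n|\ge\frac25$, so these functions have bounded first and second derivatives there. At the origin they equal $\ell\bar a_n$ and $\ell^2\bar a_n'$. They are also bounded on $\{\Xi_n>\frac14\}$. This gives \eqref{a-size}. It also shows that each function differs from its linearization at the origin by $O(\Xi_n^2)$, everywhere. Since $\E_n\Xi_n^2\le C/\ell$ by \eqref{noise-tail}, we get \eqref{a-mean}.
\end{proof}

The next lemma is a crude bound for use when finer control is lost. It also takes us down to the real axis. For $\sigma\in\Gamma$ let
\[
Y^*(\sigma):=\sup\bigl\{\Ro\LL_N(x):x\in\R,\ |x-z_N|\le4K/N\bigr\}.
\]
A \emph{terminal value at level $k$} is either $T=Y_k(\sigma)$ with $\sigma\in\Omega_{k-1}$, or, when $k=M$, $T=Y^*(\sigma)$ with $\sigma\in\Gamma$.

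\begin{lemma}\label{lem-crude}
For each $q\ge0$ there is $C_q$ such that the following holds for all $K$ large enough. Let $T$ be a terminal value at level $k$, and let $i\le k$ satisfy $\ell_i\le2\sqrt N$. On $\{|g_{n_i}(z_{n_i})|\le C_1\}$,
\[
\E_{n_i}e^{q(T-Y_i)}\le e^{C_q\ell_i}.
\]
Moreover, $Y^*\le Y_M+CK$ on $\{|g_N(z_N)|\le C_1\}$.
\end{lemma}

\begin{proof}
Keep $z:=z_{n_i}$ fixed while the at most $\ell_i$ rows up to time $n_k$ are added. By \eqref{det-bounds}, $|g_n(z)|\le C$ throughout. Hence $\Ro\log Q_n(z)\le C+|\xi_n(z)|$.

Now let $\im z'\ge0$ and $|z'-z|\le C\ell_i/N$. Apply \eqref{log-ineq} with $a=(z'-z)/(z-\lambda)$ to each eigenvalue $\lambda$ of $H_{n_k}$. This gives
\[
\Ro\bigl(L_{n_k}(z')-L_{n_k}(z)\bigr)\le N|z'-z|\,|g_{n_k}(z)|+CN|z'-z|^2\,\frac{|g_{n_k}(z)|}{\im z}\le C\ell_i.
\]
By \eqref{Lambda}, $\Lambda$ is Lipschitz for $t\in[\frac12,1]$ and $z$ in bounded subsets of the closed upper half-plane. So the centering changes by $O(\ell_i)$. We conclude that
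\[
T-Y_i\le C\ell_i+\sum_{n_i\le n<n_k}|\xi_n(z)|.
\]
Both claims follow, since \eqref{noise-tail} gives $\E_ne^{q|\xi_n(z)|}\le C_q$ once $K$ is large.
\end{proof}

The local semicircle law enters only through the following events. Let $\GG_n\in\FF_n$ be the event that
\begin{enumerate}
\item[(i)] the eigenvalue counting function of $H_n$ is within $N^{0.01}$ of $x\mapsto n\int_{-\infty}^{x\sqrt{N/n}}\rho$ on all of $\R$, and
\item[(ii)] in model (W) with $n\ge N/2$, we have $\max_i|R_n(z)_{ii}|\le2$ whenever $|\re z|\le5$ and $N^{-0.99}\le\im z\le5$.
\end{enumerate}
We let $\GG_0$ be the sure event. Let $\GG$ be the event that $\GG_n$ holds for all $n\le N$ and that $\Xi_n\le\ell_k^{-0.45}$ for every early stage $k$, every step $n$ of that stage and every $\sigma\in\Omega_{k-1}$.

\begin{lemma}\label{lem-global}
We have $\P(\GG^c)\le1/N$. On $\GG_n$, for $n_{k-1}\le n\le n_k$,
\begin{equation}\label{global-bounds}
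|\delta_n|\le C\frac{N^{0.01}}\ell,\qquad|u_n|\le\frac CN+C\frac{N^{0.01}}{\ell^2},\qquad e_n(z_n)\le\frac CN+\frac C{\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from (i) and \eqref{Lambda} by integration by parts, since $|t-\sigma^2|\ge(\im\sigma)^2$. For $n<N/2$ we have $\|R_n(z_n)\|\le C$. For $n\ge N/2$, the inequality $|\partial_zR_{ii}|\le|R_{ii}|/\im z$ extends (ii) to $|R_n(z_n)_{ii}|\le C(1+N^{0.01}/\ell)$. This proves the third bound.

Condition (i) is automatic for $n\le N^{0.01}$. For larger $n$, Lemma~\ref{A-local} applied to $\sqrt{N/n}\,H_n$ gives $\P(\GG_n^c)\le N^{-3}$. In an early stage, on $\GG_n$ and for fixed $\sigma$, \eqref{noise-tail} gives
\[
\P_n\bigl(\Xi_n>\tfrac12\ell^{-0.45}\bigr)\le Ce^{-cN^{0.05}}.
\]
Except on the event $\{|d_n|+\|v_n\|^2>N\}$, whose probability is at most $Ce^{-cN}$, the map $\sigma\mapsto\Xi_n$ is $N^C$-Lipschitz. A union bound over a net of polynomial size finishes the proof.
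\end{proof}

\section{Reduction to a random walk}\label{sec4}

We now show that $(Y_k)$ behaves like a Gaussian random walk until a control variable becomes large, and that this exception is cheap.

\subsection{Control variables}
For a small constant $\eps>0$ define
\[
\Psi_{k,n}:=|\delta_n|+\eps\ell_k|u_n|,\qquad\Phi_k:=\max_{n_{k-1}\le n\le n_k}\Psi_{k,n},\qquad\phi_k:=\Psi_{k,n_k}.
\]

\begin{lemma}[Stability]\label{lem-stability}
One can fix $\eps\in(0,\frac12)$, independent of $K$ and $N$, such that the following holds. For each late stage $k$ there is a random variable $\Theta_k\ge0$ with $\P_{n_{k-1}}(\Theta_k>x)\le Ce^{-cx^2}$ and
\begin{equation}\label{stability}
\min\{\Phi_k,\eps^2\}\le1.1\,\phi_{k-1}+\Theta_k/\ell_k\qquad\text{on }\{\phi_{k-1}\le\eps^2\}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Psi_n:=\Psi_{k,n}$, so that $\Psi_{n_{k-1}}\le\phi_{k-1}$. Let $\tau$ be the first $n\ge n_{k-1}$ with $\Psi_n>\eps^2$, or $n_k$ if that comes sooner. For $n<\tau$, Lemma~\ref{lem-step} applies in full. In both \eqref{step-delta} and \eqref{step-u} the leading terms cancel up to a factor $\delta_n$, and we get
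\begin{align*}
\delta_{n+1}-\delta_n&=(a_n-\E_na_n)+O\bigl((|u_n|+N^{-1})|\delta_n|+\ell^{-2}\bigr),\\
u_{n+1}-u_n&=(a_n'-\E_na_n')+O\bigl(\ell^{-2}|\delta_n|+|u_n|^2+N^{-2}+\ell^{-3}\bigr).
\end{align*}
For $n<\tau$ we have $\ell|u_n|\le\eps$. Since the stage is late, $\ell/N\le\eps$ and $N^{-2}\le\ell^{-4}$. So the first error term plus $\eps\ell$ times the second is at most $C(\eps\Psi_n/\ell+\ell^{-2})$, with $C$ independent of $\eps$.

By \eqref{noise-tail}, $\min\{\Xi_n,1\}$ is conditionally subgaussian with variance proxy $C/\ell$. By \eqref{a-size} and \eqref{a-mean}, the martingale differences $\ell(a_n-\E_na_n)$ and $\ell^2(a_n'-\E_na_n')$, stopped at $\tau$, have the same property. There are at most $\ell$ of each. Hence the sum $\Theta'$ of the maximal moduli of their partial sums satisfies $\P_{n_{k-1}}(\Theta'>x)\le Ce^{-cx^2}$. Summing the increments gives
\[
\max_{n\le\tau}\Psi_n\le\phi_{k-1}+C\eps\max_{n\le\tau}\Psi_n+(C+\Theta')/\ell.
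\]
Choose $\eps$ with $C\eps\le1/11$ and put $\Theta_k:=1.1(C+\Theta')$. Since $\min\{\Phi_k,\eps^2\}\le\max_{n\le\tau}\Psi_n$, the claim follows.
\end{proof}

\begin{definition}\label{def-regular}
Stage $k$ is \emph{regular} for $\sigma$ if
\begin{enumerate}
\item[(a)] $\GG_n$ holds for $n_{k-1}\le n\le n_k$,
\item[(b)] $\Xi_n\le\ell_k^{-0.45}$ for $n_{k-1}\le n<n_k$, and
\item[(c)] when the stage is late, $\Psi_{k,n}\le\ell_k^{-0.9}$ for $n_{k-1}\le n\le n_k$.
\end{enumerate}
For a late stage $k$, let $E_k$ be the event that stages $1,\dots,k-1$ are regular and that (b) or (c) fails in stage $k$.
\end{definition}

On $\GG$ all early stages are regular. So on $\GG$, either the first $k$ stages are regular or $E_i$ occurs for some late $i\le k$.

\begin{lemma}\label{lem-irregular}
Let $k$ be late. If stages $1,\dots,k-1$ are regular, then $\phi_{k-1}\le\ell_{k-1}^{-0.9}$. Moreover,
\[
\P_{n_{k-1}}(E_k)\le Ce^{-c\ell_k^{0.1}}.
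\]
\end{lemma}

\begin{proof}
If stage $k-1$ is late, the first claim is (c). Otherwise $\ell_{k-1}\asymp\sqrt N$ and it follows from \eqref{global-bounds}. For large $K$ we have $\ell_k^{-0.9}<\eps^2$, and $1.1\cdot2^{-0.9}<0.6$. By \eqref{stability}, a failure of (c) therefore forces $\Theta_k>0.4\,\ell_k^{0.1}$. By \eqref{apriori} and \eqref{noise-tail}, (b) fails with conditional probability at most $C\ell_ke^{-c\ell_k^{0.1}}$.
\end{proof}

\subsection{The backbone and its Gaussian comparison}
Let $s:=\beta^{-1}\log2$ and let $(B_k)_{k\ge0}$ be the random walk from $0$ with $\mathcal N(0,s)$ steps. For the steps $n$ of stage $k$, let $s_n$ be proportional to $1/j_n$ and normalized to have sum $s$ over the stage. Put
\[
\kappa_k:=\ell_k^{-1/4}+\ell_k/N+N\dist(\sigma,\Gamma)/\ell_k.
\]
For $\sigma\in\Omega_{k-1}$ we have
\begin{equation}\label{kappa}
\Bigl|s_n-\frac1{\beta j_n}\Bigr|\le C\frac{\kappa_k}{\ell_k}\qquad\text{and}\qquad\sum_{i\le k}\kappa_i^{1/4}\le C.
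\end{equation}

Let $\nu$ be the first time at which a condition of Definition~\ref{def-regular} is seen to fail. A failure of (b) in step $n$ is seen at time $n+1$, so $\nu$ is a stopping time. For $n$ in stage $k$ define
\[
D_n:=\begin{cases}\Ro(X_{n+1}-X_n)\,\1_{\{\Xi_n\le\ell_k^{-0.45}\}},&n<\nu,\\ \pm\sqrt{s_n},&n\ge\nu.\end{cases}
\]
The signs are fair coins, independent of the matrix and independent for different $n$ and $\sigma$. We add the coins of the steps before $n$ to $\FF_n$. The \emph{backbone} is
\[
S_k=S_k(\sigma):=\sum_{n<n_k}D_n.
\]
If the first $k$ stages are regular, then $S_i=Y_i$ for all $i\le k$.

\begin{lemma}\label{lem-moments}
For each step $n$ of stage $k$,
\[
|D_n|\le C\ell^{-0.45}\qquad\text{and}\qquad|\E_nD_n|+|\E_nD_n^2-s_n|+\E_n|D_n|^3\le C\kappa_k/\ell.
\]
If $\sigma\ne\sigma'$ lie on $\Gamma$ and $D_n'$ denotes the increment for $\sigma'$, then
\[
|\E_nD_nD_n'|\le C\kappa_k/\ell+C/(N|\sigma-\sigma'|).
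\]
\end{lemma}

\begin{proof}
Steps that use a coin satisfy all these bounds trivially, so let $n<\nu$. Then $|\delta_n|\le\ell^{-0.9}$ and $|u_n|\le C(\ell^{-1.9}+N^{-1})$, by \eqref{global-bounds} in early stages and by (c) in late ones. Put $w:=\xi_n/\sigma$. On $\{\Xi_n\le\ell^{-0.45}\}$, \eqref{step-X} and \eqref{a-size} give
\begin{equation}\label{expansion}
X_{n+1}-X_n=-w-\tfrac12w^2+O(\ell^{-1.35}+N^{-1}).
\end{equation}
By \eqref{noise-tail}, dropping the indicator changes the first two moments of $w$ by $O(\ell^{-2})$.

We have $\E_nw=0$. By \eqref{noise-cov} with $z=z'=z_n$ and by \eqref{global-bounds}, $\E_nw^2=O(\ell^{-1.9}+N^{-1})$. Taking $z'=\bar z_n$ instead,
\[
\E_n|w|^2=\frac2{\beta j_n}\Bigl(\frac n{N|\sigma|^2}+O(|\delta_n|)\Bigr)+O(\ell^{-2}+N^{-1})=\frac2{\beta j_n}+O(\ell^{-1.9}+N^{-1}).
\]
Since $(\Ro w)^2=\frac12|w|^2+\frac12\re(\omega^2w^2)$, the one-point bounds follow from \eqref{expansion} and \eqref{kappa}.

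For two points, the argument of $\sigma\sigma'$ lies in $[2\vartheta,2\pi-2\vartheta]$. Therefore
\[
|z_n-\bar z_n'|\ge|z_n-z_n'|=|\sigma-\sigma'|\,\Bigl|1-\frac n{N\sigma\sigma'}\Bigr|\ge c|\sigma-\sigma'|.
\]
As $g_n$ is bounded at both points, \eqref{noise-cov} bounds $|\E_nww'|$ and $|\E_nw\bar w'|$ by $C/(N|\sigma-\sigma'|)+C\ell^{-2}$. Now use \eqref{expansion} again.
\end{proof}

Call $F:\R^k\to(0,\infty)$ \emph{$L$-log-Lipschitz} if $|\log F(x)-\log F(x')|\le L\|x-x'\|_\infty$. Constants in the next proposition depend on $L$. We will use only finitely many values of $L$, all determined by $\beta$.

\begin{proposition}[Multiplicative comparison]\label{prop-compare}
Let $f,\tilde f$ be $L$-log-Lipschitz functions on $\R$, possibly $\FF_{n_{k-1}}$-measurable, and let $\Delta:=S_k-S_{k-1}$. Write $\langle f\rangle$ for the integral of $f$ against $\mathcal N(0,s)$.
\begin{enumerate}
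\item $\E_{n_{k-1}}f(\Delta)=e^{O(\kappa_k^{1/4})}\langle f\rangle$.
\item Let $\sigma,\sigma'\in\Gamma$ with $|\sigma-\sigma'|\ge2^{-k}$, and put $\kappa_k':=\kappa_k+2^{-k}/|\sigma-\sigma'|$. Then
\[
\E_{n_{k-1}}\bigl[f(\Delta(\sigma))\tilde f(\Delta(\sigma'))\bigr]=e^{O(\kappa_k'^{\,1/4})}\langle f\rangle\langle\tilde f\rangle.
\]
\item For every event $E$, $\ \E_{n_{k-1}}[f(\Delta)\1_E]\le C\langle f\rangle\,\P_{n_{k-1}}(E)^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be standard normal and let $\zeta:=\min\{\kappa_k,1\}^{1/2}$. Define
\[
f_n(x):=\E_Zf\Bigl(x+\bigl(\zeta+{\textstyle\sum_{n\le m<n_k}}s_m\bigr)^{1/2}Z\Bigr).
\]
Since $f(x+y)=e^{O(|y|)}f(x)$, we have $f_n\asymp f$. Differentiating the Gaussian kernel gives $|f_n^{(r)}|\le C\zeta^{-r/2}f$ for $r\le3$.

Note that $f_n(x)=\E_Zf_{n+1}(x+\sqrt{s_n}Z)$. Expand this expression and $\E_nf_{n+1}(x+D_n)$ to second order about $x$. Lemma~\ref{lem-moments} shows that
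\[
\E_nf_{n+1}(x+D_n)=f_n(x)\bigl(1+O(\zeta^{-3/2}\kappa_k/\ell)\bigr)=f_n(x)\bigl(1+O(\kappa_k^{1/4}/\ell)\bigr),
\]
with a deterministic bound on the error that is uniform in $x$. Iterate this over the $O(\ell)$ steps of the stage. At the two ends, $f_{n_k}=e^{O(\sqrt\zeta)}f$ and $f_{n_{k-1}}(0)=e^{O(\sqrt\zeta)}\langle f\rangle$. This proves (1).

For (2), run the same argument for the product $f_n(x)\tilde f_n(x')$, with $\kappa_k'$ in place of $\kappa_k$. The one new second-order term involves $\E_nD_nD_n'$, which is $O(\kappa_k'/\ell)$. Part (3) follows from the Cauchy--Schwarz inequality, from (1) applied to $f^2$, and from $\langle f^2\rangle\le C\langle f\rangle^2$.
\end{proof}

Integrating out the last steps of $B$ preserves the $L$-log-Lipschitz property. So backward induction on (1) shows that, for $i<k$ and every $L$-log-Lipschitz $F$ on $\R^{k-i}$,
\begin{equation}\label{path-compare}
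\E_{n_i}F(S_{i+1}-S_i,\dots,S_k-S_i)=\exp\Bigl\{O\Bigl(\sum_{i<l\le k}\kappa_l^{1/4}\Bigr)\Bigr\}\,\E F(B_1,\dots,B_{k-i}).
\end{equation}
By \eqref{kappa}, the prefactor lies between two positive constants, however small the expectation may be.

\subsection{Cost of an irregular stage}
Lemma~\ref{lem-crude} costs a factor $e^{C\ell}$, which the probability in Lemma~\ref{lem-irregular} cannot absorb. The Gaussian tail in Lemma~\ref{lem-stability} reduces this cost to a power of $\ell$.

\begin{lemma}\label{lem-cost}
Fix $p>0$ and let $K$ be large enough. There are $C,c>0$, depending also on $p$ and $K$, such that for every terminal value $T$ at level $k$ and every late $i\le k$,
\[
\E_{n_{i-1}}\bigl[e^{p(T-Y_{i-1})}\1_{E_i}\bigr]\le Ce^{-c\ell_i^{0.1}}.
\]
\end{lemma}

\begin{proof}
Let $q:=2p$. We claim that there are constants $A_0$ and $A_1$ such that, for all $i\le k$ with $\ell_i\le2\sqrt N$,
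\begin{equation}\label{lyapunov}
\E_{n_i}e^{q(T-Y_i)}\le A_0^{k-i+1}\exp\bigl(A_1\ell_i\min\{\phi_i,\eps^2\}^2\bigr)\qquad\text{on }\{|g_{n_i}(z_{n_i})|\le C_1\}.
\end{equation}
We choose $A_1$ first, then $K$, and then $A_0\ge1$. By Lemma~\ref{lem-crude}, \eqref{lyapunov} holds for $i=k$ if $A_0$ is large. The same lemma gives it on $\{\phi_i>\eps^2\}$ for every $i$, provided $A_1\eps^4\ge C_q$.

We proceed by downward induction. Let $i<k$, assume $\phi_i\le\eps^2$, and write $\ell:=\ell_{i+1}$ and $\bar\Phi:=\min\{\Phi_{i+1},\eps^2\}$. By \eqref{apriori}, $|g_n(z_n)|\le C_1$ throughout stage $i+1$. So $\delta_n$ is bounded there, and hence $|\delta_n|\le C\bar\Phi$. Summing \eqref{step-X} and using \eqref{log-ineq} gives
\[
Y_{i+1}-Y_i\le G+C\ell\bar\Phi^2+C,\qquad G:=\sum_{n_i\le n<n_{i+1}}\Bigl(-\Ro(\xi_n/\sigma)+C\min\{\Xi_n,\Xi_n^2\}\Bigr).
\]
Each summand of $G$ is $O(\Xi_n)$ and has conditional mean $O(1/\ell)$. Using $e^x\le1+x+x^2e^{|x|}$ and \eqref{noise-tail}, we get $\E_{n_i}e^{2qG}\le(1+C_q'/\ell)^\ell\le e^{C_q'}$ for large $K$.

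By \eqref{stability} and $\ell=\ell_i/2$,
\[
\ell\bar\Phi^2\le\tfrac34\ell_i\phi_i^2+6\,\Theta_{i+1}^2/\ell.
\]
Require also $A_1\ge3Cq$, so that $A_1+Cq\le\frac43A_1$. Since $\phi_{i+1}\le\Phi_{i+1}$, the induction hypothesis yields
\[
\E_{n_i}e^{q(T-Y_i)}\le A_0^{k-i}\,e^{A_1\ell_i\phi_i^2}\ \E_{n_i}\exp\bigl(qG+qC+8A_1\Theta_{i+1}^2/\ell\bigr).
\]
As $\ell\ge K$, the Cauchy--Schwarz inequality bounds the last expectation by a constant once $K$ is large compared with $A_1$. Taking $A_0$ above that constant proves \eqref{lyapunov}.

Now let $i$ be late and let the stages before $i$ be regular. Then $\ell_{i-1}\phi_{i-1}^2\le1$ by Lemma~\ref{lem-irregular}. Since $2^{k-i}\le\ell_i$, \eqref{lyapunov} gives $\E_{n_{i-1}}e^{q(T-Y_{i-1})}\le C\ell_i^C$. The Cauchy--Schwarz inequality and Lemma~\ref{lem-irregular} complete the proof.
\end{proof}

\section{Extreme values}\label{sec5}

\subsection{Gaussian walk below a curve}
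Put
\[
\theta:=\sqrt{2\beta},\qquad\mu:=\theta s-\frac3{2\theta}\frac{\log M}M,\qquad\theta_M:=\frac\mu s,\qquad\psi:=\frac{\mu^2}{2s},\qquad\bar B_k:=B_k-\mu k.
\]
For fixed $K$, the difference $\mu M-m_N$ stays bounded as $N\to\infty$, and $0\le\theta-\theta_M\le C(\log M)/M$. Since $\theta^2s/2=\log2$, and since $x^{-1}\log x$ decreases for $x\ge3$, we have for $0\le k\le M$
\begin{equation}\label{psi}
e^{-\psi k}\asymp2^{-k}M^{3k/(2M)}\qquad\text{and}\qquad M^{k/M}\le C(1+k).
\end{equation}

The law of $(\bar B_l)_{l\le k}$ has density $e^{-\theta_Mx_k-\psi k}$ with respect to that of $(B_l)_{l\le k}$. So Lemma~\ref{A-ballot} gives, for fixed $A\ge0$, all $u\ge0$ and all integers $r\ge0$,
\begin{multline}\label{ballot-up}
\P\Bigl(\bar B_l\le u+A\log\bigl(1+l\wedge(k-l)\bigr)\ \forall l\le k,\ \ u-\bar B_k\in[r,r+1]\Bigr)\\
\le C\frac{(1+u)(1+r)}{(1+k)^{3/2}}\,e^{-\psi k-\theta_M(u-r)}.
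\end{multline}
It also gives, for $k\ge1$,
\begin{equation}\label{ballot-low}
\P\bigl(\bar B_l\le0\ \forall l\le k,\ \bar B_k\ge-1\bigr)\ge ck^{-3/2}e^{-\psi k}.
\end{equation}

\subsection{Upper bound}
In this subsection $K$ is a fixed large integer on which constants may depend. Let $p:=2\theta$ and $y\ge1$. Define the barrier
\[
b_k:=\mu k+y+\frac3\theta\log k_*,\qquad k_*:=1+k\wedge(M-k),\qquad0\le k\le M.
\]

\begin{lemma}\label{lem-J}
For $1\le k\le M$ and $\sigma\in\Omega_{k-1}$,
\[
J_k(\sigma):=\E\bigl[e^{p(S_k-b_k)};\,S_l\le b_l\ \forall l\le k\bigr]\le C\,2^{-k}k_*^{-2}\,ye^{-\theta_My}.
\]
The same bound holds for $J_0:=e^{-py}$.
\end{lemma}

\begin{proof}
The integrand is at most $F(S_1,\dots,S_k)$, where
\[
F(x):=\exp\Bigl(p(x_k-b_k)-2p\max_{l\le k}(x_l-b_l)^+\Bigr)
\]
is $3p$-log-Lipschitz. So $J_k\le C\,\E F(B)$ by \eqref{path-compare}.

For integers $a,r\ge0$, consider the event that $\max_l(B_l-b_l)^+\in[a,a+1)$ and $b_k+a+1-B_k\in[r,r+1]$. These events cover the probability space, and on each of them $F(B)\le Ce^{-p(a+r)}$. For $l\le k$ we have $\log l_*\le\log k_*+\log(1+l\wedge(k-l))$. Hence \eqref{ballot-up} applies with $A=3/\theta$ and $u=y+\frac3\theta\log k_*+a+1$. Since $p-\theta_M\ge\theta$, the sums over $a$ and $r$ converge. With \eqref{psi} we obtain
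\[
\E F(B)\le C\,2^{-k}(y+\log k_*)\,k_*^{-3\theta_M/\theta}e^{-\theta_My}.
\]
This proves the claim, because $3\theta_M/\theta\ge5/2$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tail}]
For $1\le k\le M$, let $\mathcal C_k$ be the event that $k$ is the first index with $\sup_{\Omega_k}Y_k>b_k$. Let $\mathcal C_{M+1}$ be the event that there is no such index but $\MM_N>b_{M+1}:=b_M$. We first show that
\begin{equation}\label{first-crossing}
\P(\mathcal C_k\cap\GG)\le C\,2^k\sup_\sigma\E\bigl[e^{p(T-b_k)};\,\GG,\ Y_l\le b_l\ \forall l<k\bigr].
\end{equation}
Here $T=Y_k$ and $\sigma\in\Omega_{k-1}$ if $k\le M$, while $T=Y^*$ and $\sigma\in\Gamma$ if $k=M+1$.

Let $k\le M$. The function $e^{pY_k}$ is subharmonic in $\sigma$, and $\Omega_{k-1}$ contains a disc of radius $c2^{-k}$ about each point of $\Omega_k$. So on $\mathcal C_k$ the mean value inequality gives
\[
1\le C4^k\int_{\Omega_{k-1}}e^{p(Y_k-b_k)}.
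\]
On the same event, $Y_l\le b_l$ on all of $\Omega_{k-1}$ for each $l<k$, because the sets $\Omega_l$ are nested. The area of $\Omega_{k-1}$ is $O(2^{-k})$, so Fubini's theorem gives \eqref{first-crossing}. For $k=M+1$, take $O(2^M)$ points of $\Gamma$ with angular spacing at most $K/N$. Then $\MM_N$ is at most the maximum of $Y^*$ over these points, and a union bound gives \eqref{first-crossing}.

We split the expectation in \eqref{first-crossing} according to the first irregular stage. Suppose first that all stages up to $k\wedge M$ are regular, so that $Y_l=S_l$ for $l\le k\wedge M$. This part is at most $CJ_{k-1}$. That follows from Proposition~\ref{prop-compare}(1) if $k\le M$, and from the last clause of Lemma~\ref{lem-crude} if $k=M+1$.

Otherwise $E_i$ occurs for a late $i\le k\wedge M$, and $Y_l=S_l$ for $l<i$. Keep the barrier only for $l<i$ and condition on $\FF_{n_{i-1}}$. Since $e^{p(b_{i-1}-b_k)}\le C\ell_i^C$, Lemma~\ref{lem-cost} bounds this part by $Ce^{-c\ell_i^{0.1}}J_{i-1}$.

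Finally, $\sum_{k=i}^{M+1}2^{k-i}\le C\ell_i$. Lemma~\ref{lem-J} therefore gives
\[
\sum_{k=1}^{M+1}\P(\mathcal C_k\cap\GG)\le Cye^{-\theta_My}\Bigl(\sum_{k=0}^Mk_*^{-2}+\sum_{i=1}^M\ell_ie^{-c\ell_i^{0.1}}\Bigr)\le Cye^{-\theta_My}.
\]
Hence $\P(\MM_N>\mu M+y)\le Cye^{-\theta_My}+N^{-1}$. For $y\le2\sqrt{\log N}$ the right-hand side is at most $Cye^{-\theta y}$. The theorem follows because $\mu M-m_N$ is bounded.
\end{proof}

\subsection{Lower bound}
Now let $k_0$ and $K$ be large integers. Constants depend on neither, but $N$ is large depending on both. Put $M':=M-k_0$. For $x\in\R^{M'}$ define
\[
\mathfrak d(x):=\max\Bigl\{0,\ \max_{l\le M'}(x_l-\mu l),\ \mu M'-1-x_{M'}\Bigr\},\qquad F(x):=e^{-2\theta\mathfrak d(x)}.
\]
The function $F$ is a $2\theta$-log-Lipschitz version of the indicator of the event in \eqref{ballot-low}. Let $F_i(x_1,\dots,x_i)$ be the conditional expectation of $F(B)$ given $B_l=x_l$ for $l\le i$. In particular $F_0=\E F(B)$.

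\begin{lemma}\label{lem-F}
For all $a\ge1$ and $0\le i\le M'$,
\begin{gather}
\E\min\{F(B),e^{-2\theta a}\}\le Ce^{-\theta a/2}F_0,\label{F-tail}\\
\E F_i(B_1,\dots,B_i)^2\le CF_0^2\,2^i\bigl(1+i\wedge(M'-i)\bigr)^{-3/2}.\label{F-second}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ballot-low}, $F_0\ge cM^{-3/2}e^{-\psi M'}$. Put $m:=M'-i$. For an integer $a\ge1$ let $\pi_a:=\P(\mathfrak d(B)\le a\mid B_1,\dots,B_i)$. Apply \eqref{ballot-up} to the last $m$ steps with $u=a-\bar B_i$, and sum over $r\le2a+1$. This gives
\[
\pi_a\le Ca\,(1+a-\bar B_i)\,e^{\theta_M(\bar B_i+a)}\frac{e^{-\psi m}}{(1+m)^{3/2}}\,\1_{\{\bar B_l\le a\ \forall l\le i\}}.
\]
For $i=0$ this reads $\P(\mathfrak d(B)\le a)\le Ca^2e^{\theta a}F_0$. Summing over the integer part of $\mathfrak d(B)$ yields \eqref{F-tail}.

For general $i$, square the bound and apply \eqref{ballot-up} to the first $i$ steps with $u=a$. We get
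\[
\E\pi_a^2\le Ca^3e^{3\theta a}\frac{e^{-2\psi m-\psi i}}{(1+m)^3(1+i)^{3/2}}.
\]
Since $F_i\le\sum_{a\ge1}e^{-2\theta(a-1)}\pi_a$, Minkowski's inequality and \eqref{psi} give
\[
\frac{\E F_i^2}{F_0^2}\le C\,2^iM^{-3i/(2M)}\frac{M^3}{(1+m)^3(1+i)^{3/2}}.
\]
This implies \eqref{F-second} for $i\le M'/2$. For $i>M'/2$, take $N$ so large that $M^{k_0/M}\le2$. Then \eqref{psi} gives $M^{-3i/(2M)}\le CM^{-3/2}(1+m)^{3/2}$, and \eqref{F-second} follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Theorem~\ref{thm-tail}, only the lower bound remains. Let $V$ consist of $2^M$ equally spaced points on the arc of $\Gamma$ where $\re z_N$ lies in the middle third of $I$. Put
\[
W_\sigma:=\frac1{F_0}F\bigl((S_{k_0+l}(\sigma)-S_{k_0}(\sigma))_{l\le M'}\bigr),\qquad W:=\frac1{|V|}\sum_{\sigma\in V}W_\sigma,\qquad\mathfrak r:=K^{-1/16}+2^{-k_0/8}.
\]

\emph{Step 1: $W$ is concentrated.} On $\Gamma$ we have $\sum_{k>k_0}\kappa_k^{1/4}\le C\mathfrak r$. So $\E W=1+O(\mathfrak r)$ by \eqref{path-compare}.

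If $|\sigma-\sigma'|\ge2^{-k_0/2}$, then also $\sum_{k>k_0}\kappa_k'^{\,1/4}\le C\mathfrak r$. Backward induction on Proposition~\ref{prop-compare}(2) gives $\E W_\sigma W_{\sigma'}=1+O(\mathfrak r)$ for these pairs.

For any other pair, let $k$ be the least index in $[k_0,M]$ with $2^{-k}\le|\sigma-\sigma'|$, or $k:=M$ if there is none. Put $i:=k-k_0$. Apply Proposition~\ref{prop-compare}(2) to the stages after $k$. Then use the Cauchy--Schwarz inequality, and \eqref{path-compare} for the $4\theta$-log-Lipschitz function $F_i^2$. With \eqref{F-second}, this gives
\[
\E W_\sigma W_{\sigma'}\le C\,\frac{\E F_i(B_1,\dots,B_i)^2}{F_0^2}\le C\,2^i\bigl(1+i\wedge(M'-i)\bigr)^{-3/2}.
\]
The pairs of this kind with $i=0$ form a fraction at most $C2^{-k_0/2}$ of $V\times V$. Those with a given $i\ge1$ form a fraction at most $C2^{-k_0-i}$. Hence $\E W^2\le1+C\mathfrak r$, and Chebyshev's inequality gives
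\begin{equation}\label{W-large}
\P(W<\tfrac12)\le C\mathfrak r.
\end{equation}

\emph{Step 2: the weight sits on high points.} Given $a\ge1$, call $\sigma$ \emph{successful} if all stages are regular for $\sigma$, $S_{k_0}\ge-a$, and $\mathfrak d\le a$ for the path defining $W_\sigma$. A successful $\sigma$ satisfies
\begin{equation}\label{success}
\Ro\LL_N(z_N)=S_M\ge\mu M'-2a-1.
\end{equation}
We bound the contribution to $\E W_\sigma$ of each way to fail on $\GG$.
\begin{itemize}
\item By \eqref{path-compare} and \eqref{F-tail}, the event $\{\mathfrak d>a\}$ contributes at most $Ce^{-\theta a/2}$.
\item By \eqref{path-compare}, the event $\{S_{k_0}<-a\}$ contributes at most $Ce^{-a}\E e^{-S_{k_0}}\le Ce^{-a+sk_0/2}$.
\item For late $k$ we have $k>k_0$. Apply Proposition~\ref{prop-compare}(3) in stage $k$ and Proposition~\ref{prop-compare}(1) in the other stages. By Lemma~\ref{lem-irregular}, $E_k$ contributes at most $Ce^{-c\ell_k^{0.1}}$. The sum over $k$ is at most $C\mathfrak r$.
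\end{itemize}
Choose $a=a(k_0,K)$ so that the first two contributions are at most $\mathfrak r$. Then
\[
\E\bigl[W;\ \GG,\ \text{no $\sigma\in V$ is successful}\bigr]\le C\mathfrak r.
\]
By Markov's inequality, \eqref{W-large} and Lemma~\ref{lem-global}, a successful point exists with probability at least $1-C\mathfrak r$.

\emph{Step 3: passage to the real axis.} Let $z:=z_N(\sigma)$ for a successful $\sigma$. For real $\lambda$, the function $\log(z-\lambda)$ is the Poisson integral of its boundary values, and so the same holds for $\LL_N$. Since $\im z\le K/N$ and $\re z$ lies in the middle third of $I$, the harmonic measure of $\R\setminus I$ from $z$ is at most $CK/N$.

For all real $x$ we have $\Ro\LL_N(x)\le CN+\sum_i\lambda_i^2$. For $\omega=\pm\mathrm i$ this is clear from \eqref{counting}. For $\omega=1$ it follows from
\[
\log|x-\lambda|\le\log(1+|x|)+\log(1+|\lambda|),\qquad\int\log|x-y|\rho(y)\,dy\ge\log(1+|x|)-C.
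\]
Therefore
\[
\Ro\LL_N(z)\le\max\{\MM_N,0\}+CK\Bigl(1+\frac1N\sum_i\lambda_i^2\Bigr).
\]
By \eqref{border}, $\E\sum_i\lambda_i^2=\sum_n\E(d_n^2+2\|v_n\|^2)\le CN$. So the last term is at most $CK/\mathfrak r$ with probability at least $1-\mathfrak r$.

Combining this with \eqref{success}, we find $y=y(k_0,K)<\infty$ such that
\[
\limsup_{N\to\infty}\P(\MM_N<m_N-y)\le C\mathfrak r.
\]
Since $\mathfrak r\to0$ as $k_0,K\to\infty$, the theorem is proved.
\end{proof}

\subsection{Eigenvalue rigidity}

\begin{proof}[Proof of Corollary~\ref{cor-rigidity}]
Let $f:=\im\LL_N$ on $\R$ and $\Delta_i:=\pi N\int_{\gamma_i}^{\lambda_i}\rho$. By \eqref{counting},
\[
\Delta_i\le f(\lambda_i-)\qquad\text{and}\qquad-\Delta_i\le-f(\lambda_i).
\]
Conversely, if $\lambda_i\le x<\lambda_{i+1}$, then
\[
f(x)\le\Delta_{i+1}+\pi\qquad\text{and}\qquad-f(x)\le-\Delta_i.
\]
On $\GG_N$ we have $|\lambda_i-\gamma_i|\le C_\alpha N^{-0.99}$ for $\alpha N\le i\le(1-\alpha)N$. Hence $\Delta_i=\pi N\rho(\gamma_i)(\lambda_i-\gamma_i)+o(1)$, uniformly in these $i$.

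Let $I_\alpha$ be the interval between the $\alpha$-quantile and the $(1-\alpha)$-quantile of $\rho$. Choose compact intervals $I_-$ and $I_+$ in $(-2,2)$, slightly smaller and slightly larger than $I_\alpha$ at both ends. On $\GG_N$, for large $N$,
\[
\sup_{I_-}(\pm f)-\pi\le\max_{\alpha N\le i\le(1-\alpha)N}\pm\Delta_i\le\sup_{I_+}(\pm f).
\]
Now apply Theorem~\ref{thm-main} to $I_-$ and $I_+$.
\end{proof}

\appendix
\section{Quoted results}

These are the results from the literature on which the proofs rely.

\begin{lemma}[Bordering; {\cite{FR}, \cite[Section 4.3]{Forrester}}]\label{A-corners}
Let $H_n$ be diagonal, with entries of joint density proportional to $\prod_{i<j\le n}|\lambda_i-\lambda_j|^\beta e^{-\frac{\beta N}4\sum\lambda_i^2}$. Let $(v_n,d_n)$ be independent of $H_n$ and distributed as described below \eqref{border} for model {\rm(G)}. Then the eigenvalues of the bordered matrix in \eqref{border} have a density of the same form in $n+1$ variables.
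\end{lemma}

\begin{lemma}[Local law; {\cite{EYY,BK}} for (W), {\cite{BEY}} for (G)]\label{A-local}
Consider either model in dimension $n$, and fix $\delta,D>0$. For $n$ large, depending only on $\delta$, $D$, $\beta$ and $c_0$, the following hold with probability at least $1-n^{-D}$.
\begin{enumerate}
\item $\sup_{x\in\R}\bigl|\#\{i:\lambda_i\le x\}-n\int_{-\infty}^x\rho\bigr|\le n^\delta$.
\item In model {\rm(W)}, $\max_i|((z-H)^{-1})_{ii}|\le1+\delta$ for all $z$ with $|\re z|\le10$ and $n^{-1+\delta}\le\im z\le10$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Hanson--Wright and Bernstein inequalities; {\cite{RV}}]\label{A-HW}
Let $A$ be a deterministic complex $n\times n$ matrix, diagonal in model {\rm(G)}. Then
\[
\P\bigl(|v_n^*Av_n-N^{-1}\Tr A|>x\bigr)\le C\exp\Bigl(-c\min\Bigl\{\frac{N^2x^2}{\|A\|_{\rm HS}^2},\frac{Nx}{\|A\|}\Bigr\}\Bigr).
\]
\end{lemma}

In model (W) this is the Hanson--Wright inequality, applied to the real and imaginary parts of the form. In model (G) it is Bernstein's inequality for independent subexponential variables.

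\begin{lemma}[Ballot estimates; {\cite[Section 2]{BDZ}, \cite{AS}}]\label{A-ballot}
Let $B$ be a centered Gaussian random walk from $0$ with step variance $s>0$, and let $A\ge0$. There are $C,c>0$ such that, for all $k\ge0$, $u\ge0$ and $r\ge0$,
\[
\P\Bigl(B_l\le u+A\log\bigl(1+l\wedge(k-l)\bigr)\ \forall l\le k,\ \ u-B_k\in[r,r+1]\Bigr)\le C\frac{(1+u)(1+r)}{(1+k)^{3/2}},
\]
and
\[
\P\bigl(B_l\le0\ \forall l\le k,\ B_k\ge-1\bigr)\ge c\,(1+k)^{-3/2}.
\]
\end{lemma}

For Gaussian steps and more general curves, see also \cite[Sections 4.2--4.3]{BL}.

\end{document}
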